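\documentclass[a4paper, 11pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb, amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title[Failure of the dimension conjecture]{Failure of the dimension conjecture \\ for algebras of holomorphic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smoothly bounded pseudoconvex domains $D_n\subset\C^n$, one for each $n\geq 3$, whose algebras $A(D_n)$ are all isomorphic as Banach spaces. The main step is to show that every separable Banach space is complemented in $P(K)$ for some compact $K\subset\C^2$.
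\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many spaces of holomorphic functions are both algebras and Banach spaces. The algebra structure retains a great deal of the underlying geometry, and it is an old problem to find out how much is retained by the linear topological structure alone.

We begin with some notation. All Banach spaces are complex, and all operators are linear and bounded. We write $X\simeq W$ if $X$ and $W$ are isomorphic. We write $X\prec W$ if $X$ is isomorphic to a complemented subspace of $W$, that is, if there are operators
\[
J:X\longrightarrow W,\qquad Q:W\longrightarrow X,\qquad QJ=I.
\]
For a uniform algebra $A$ attached to a subset of $\C^n$, we ask \emph{which spaces $X$ can satisfy $X\prec A$, and whether the isomorphism class of $A$ determines $n$.} Sections \ref{dim_sec} and \ref{poly_sec} state our answers for two classes of algebras, and Section \ref{overview_sec} describes the method.

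\subsection{The dimension problem for domain algebras}\label{dim_sec}

\begin{dfn}[Domain algebras]
If $D\subset\C^n$ is a bounded domain, $A(D)$ is the space of continuous functions on $\overline D$ that are holomorphic in $D$, with the supremum norm.
\end{dfn}

The \emph{dimension conjecture} asserts that $A(D)\not\simeq A(D')$ whenever $D\subset\C^n$ and $D'\subset\C^m$ are bounded domains and $n\neq m$. We refer to \cite{gamelin_kislyakov} and \cite{pelczynski_cbms} for the problem and its history. It has been confirmed in several basic cases. Henkin distinguished the disc from the bidisc \cite{henkin67}, and the ball from the bidisc \cite{henkin68}. Mityagin and Pe\l czy\'nski distinguished the disc from the balls of higher dimension \cite{mityagin_pelczynski}. Bourgain proved the conjecture for all pairs of polydiscs, and indicated extensions to products of strongly pseudoconvex domains \cite{bourgain_dim}.

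Our first result is that the conjecture is false, even for pseudoconvex domains with $C^\infty$ boundary. Let $\U$ be Pe\l czy\'nski's universal basis space, which is recalled in Section \ref{universal_sec}.

\begin{thm}\label{intr_dim_thm}
For every $n\geq3$ there is a bounded, smoothly bounded, star-shaped pseudoconvex domain $D_n\subset\C^n$ such that $A(D_n)\simeq\U$. In particular,
\[
A(D_3)\simeq A(D_4)\simeq A(D_5)\simeq\cdots.
\]
\end{thm}

If $D$ is strongly pseudoconvex, then $A(D)$ has the Dunford--Pettis property \cite{bourgain_dp, cole_gamelin} and Pe\l czy\'nski's property (V) \cite{saccone95}. Both properties pass to complemented subspaces. Since $\ell^2\prec\U$ and $\ell^1\prec\U$, both fail for $A(D_n)$, so neither result extends to smoothly bounded weakly pseudoconvex domains. We note that Saccone \cite[Section 1]{saccone97} knew of no uniform algebra on a compact subset of Euclidean space without property (V).

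Theorem \ref{intr_dim_thm} leaves aside pairs of domains one of which has dimension $1$ or $2$. Our method also says nothing about convex or strongly pseudoconvex domains.

\subsection{Complemented subspaces of polynomial algebras}\label{poly_sec}

The domains $D_n$ are built from a second class of algebras.

\begin{dfn}[Polynomial algebras]
If $K\subset\C^n$ is compact, $P(K)$ is the closure in $C(K)$ of the holomorphic polynomials.
\end{dfn}

Milne \cite{milne} proved that every Banach space $X$ is complemented in a uniform algebra, namely the one generated by $X$ on the unit ball of $X^*$. This algebra has one generator for each dimension of $X$. We show that, for separable $X$, two generators are enough.

\begin{thm}\label{intr_poly_thm}
Let $X$ be a separable Banach space and let $\eps>0$. There are a nonempty polynomially convex compact subset $K$ of the closed unit ball of $\C^2$, and operators $J:X\to P(K)$ and $Q:P(K)\to X$, such that $QJ=I$ and $\|J\|\,\|Q\|\leq1+\eps$.
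\end{thm}

Taking for $X$ a separable space without the approximation property \cite{enflo}, we get the following.

\begin{cor}
There is a polynomially convex compact set $K\subset\C^2$ such that $P(K)$ fails the approximation property.
\end{cor}

We add two comments on Theorem \ref{intr_poly_thm}.
\begin{enumerate}
\item The dimension $2$ is optimal. If $K\subset\C$, then $P(K)$ has property (V) \cite{saccone95}, so $\ell^1\not\prec P(K)$.
\item No approximation property of $X$ is assumed. A basis is needed only when passing from $P(K)$ to $A(D)$.
\end{enumerate}

\subsection{General overview of the paper}\label{overview_sec}

One of our tools, localization by powers of a peaking function, appears in Dall'Ara's proof that a wide class of orthogonal projections is unbounded on $L^1$ \cite{dallara}. He composes an element $f_0$ of an algebra with a peaking function of one variable, and takes high powers of the result. A hypothetical boundedness property of the whole space is thereby concentrated on individual fibers of $f_0$, which are too small to carry it. Our localization runs in the opposite direction. We arrange that one fiber carries a very large Banach space, and then the powers of the peaking function transport that space to the whole algebra. The scheme is
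\[
\U\ \prec\ P(K)\ =\ A(D)|_{\{w=1\}},\qquad\text{hence}\qquad \U\ \prec\ A(D)\ \prec\ \U,
\]
where $w$ is the last coordinate.

Section \ref{setting_sec} sets up the localization abstractly, and Section \ref{abstract_sec} derives from it a criterion for a uniform algebra to be isomorphic to $\U$. The lifting lemma used there is a simple case of the classical linear extension theory \cite{michael_pelczynski, davie}. In Section \ref{domain_sec} we deduce Theorem \ref{intr_dim_thm} from Theorem \ref{intr_poly_thm}. Placing a polynomially convex set in the boundary of a smooth pseudoconvex domain, as we do there, is a known device; see \cite{catlin, sibony}.

The main work is in Sections \ref{lemmas_sec} and \ref{proof_sec}, which prove Theorem \ref{intr_poly_thm} and do not depend on the preceding sections. As in Milne's theorem, the projection is a derivative at the origin of $X^*$. The difficulty is to simulate infinitely many independent complex variables with only two. We do so by drawing a fine grid of complex lines of $\C^3$ inside $\C^2$, and iterating. Towers of curves of a similar kind appear in Wermer's example \cite{wermer}, and the small poles by which we remove unwanted crossings are modelled on Rossi's argument that $R(K)$ is doubly generated \cite{rossi}.

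\section{The Abstract Setting}\label{setting_sec}

Let $Y$ be a \emph{compact metric} space, and let $A\subseteq C(Y)$ be a \emph{closed subalgebra with unit}. In particular, $A$ is separable. We are given $f_0\in A$ with $|f_0|\leq1$ such that the fiber
\[
Z:=\{y\in Y\colon\ f_0(y)=1\}
\]
is nonempty. We denote by $R:A\to C(Z)$ the restriction operator, and by $A_Z$ its range, normed as a subspace of $C(Z)$.

The principal branch of $(1-t)^{1/2}$ is a uniform limit of polynomials on the closed unit disc. Hence $s:=(1-f_0)^{1/2}$ belongs to $A$. It vanishes exactly on $Z$, and
\begin{equation}\label{sector}
|s|\leq\sqrt2\,\Re(s)\qquad\text{on }Y.
\end{equation}
Thus $e^{-s}\in A$ is a \emph{peaking function} for $Z$: it equals $1$ on $Z$ and has modulus less than $1$ elsewhere.

\section{A general universality result}\label{abstract_sec}

We keep the notation of Section \ref{setting_sec}. Recall that a Banach space has the \emph{bounded approximation property} if its identity operator is a pointwise limit of a bounded net of finite rank operators.

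\begin{thm}\label{abstract_thm}
The space $A_Z$ is closed in $C(Z)$. If
\begin{itemize}
\item[i)] $A$ has the bounded approximation property, and
\item[ii)] $\U\prec A_Z$,
\end{itemize}
then $A\simeq\U$.
\end{thm}

The two ingredients of the proof are given in Sections \ref{powers_sec} and \ref{universal_sec}, and they are combined in Section \ref{abstract_proof_sec}.

\subsection{Powers of the peaking function}\label{powers_sec}

\begin{lem}\label{lifting_lem}
The space $A_Z$ is closed. If $X$ has a Schauder basis and $J:X\to A_Z$ is an operator, then there is an operator $\widetilde J:X\to A$ with $R\widetilde J=J$.
\end{lem}

\begin{proof}
For $f\in A$ we have $R(fe^{-ms})=Rf$, and $\|fe^{-ms}\|\to\|Rf\|$ as $m\to\infty$. So $A_Z$ is isometric to $A/\ker R$, and is closed.

Let $\{e_j\}$ be a normalized basis of $X$, whose partial sum projections have norm at most $b$. Choose $g_j\in A$ with $Rg_j=Je_j$. Let $V_j$ be the set of $y\in Y$ for which the functional $e_i\mapsto g_i(y)$ on the span of $e_1,\ldots,e_j$ has norm less than $\|J\|+1$. The $V_j$ form a decreasing sequence of open neighborhoods of $Z$. Choose integers $0<m_1<m_2<\cdots$ such that $|g_je^{-m_js}|\leq2^{-j}$ on $Y\setminus V_j$. For $x=\sum_{j\leq N}a_je_j$, put
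\[
\widetilde Jx:=\sum_{j\leq N}a_jg_je^{-m_js}.
\]
Then $R\widetilde Jx=Jx$, and it remains to bound $\widetilde Jx$.

Fix $y\in Y$. Let $k\leq N$ be the largest index with $y\in V_k$, or $k=0$ if there is none. Since $|a_j|\leq2b\|x\|$, the terms with $j>k$ contribute at most $2b\|x\|$ at $y$. For $j\leq k$, we have $|\sum_{i\leq j}a_ig_i(y)|\leq b(\|J\|+1)\|x\|$. Moreover, by \eqref{sector},
\[
\sum_j\left|e^{-m_js}-e^{-m_{j+1}s}\right|\leq\int_0^\infty|s|e^{-t\Re(s)}dt\leq\sqrt2 .
\]
Summing by parts, we see that the terms with $j\leq k$ contribute at most $(1+\sqrt2)b(\|J\|+1)\|x\|$. Hence $\widetilde J$ is bounded, and it extends to $X$.
\end{proof}

\subsection{Pe\l czy\'nski's universal space}\label{universal_sec}

The next statement combines the results of \cite{pelczynski69} and \cite{pelczynski71, jrz}. See also \cite[Theorems 1.e.13 and 2.d.10]{lt}.

\begin{thm}[Pe\l czy\'nski; Johnson--Rosenthal--Zippin]\label{universal_thm}
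There is a Banach space $\U$ with a Schauder basis such that $X\prec\U$ for every separable Banach space $X$ with the bounded approximation property.
\end{thm}

We recall the standard uniqueness argument, known as Pe\l czy\'nski's decomposition method.

\begin{cor}\label{unique_cor}
If $W\prec\U$ and $\U\prec W$, then $W\simeq\U$.
\end{cor}

\begin{proof}
The space $E:=c_0(\U)$ has the bounded approximation property, so $E\prec\U\prec E$. Thus $E\simeq W\oplus W'$ and $W\simeq E\oplus E'$ for some $W'$ and $E'$. Since $E\simeq c_0(E)$,
\[
E\simeq c_0(W)\oplus c_0(W')\simeq W\oplus E\simeq E\oplus E'\oplus E\simeq E\oplus E'\simeq W.
\]
The same argument gives $E\simeq\U$.
\end{proof}

\subsection{Proof of Theorem \ref{abstract_thm}}\label{abstract_proof_sec}

Closedness of $A_Z$ is part of Lemma \ref{lifting_lem}. By ii), there are $J:\U\to A_Z$ and $Q:A_Z\to\U$ with $QJ=I$. The lifting given by the lemma satisfies $(QR)\widetilde J=I$, so $\U\prec A$. By i) and Theorem \ref{universal_thm}, $A\prec\U$. Now apply Corollary \ref{unique_cor}. \qed

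\section{Peak sets from pseudoconvex domains}\label{domain_sec}

We now produce domain algebras to which Theorem \ref{abstract_thm} applies.

\subsection{Star-shaped domains}

We call a bounded domain $D$ \emph{strictly star-shaped} if $t\overline D\subset D$ for every $t\in[0,1)$.

\begin{lem}\label{bap_lem}
If $D$ is strictly star-shaped, then $A(D)$ has the bounded approximation property.
\end{lem}

\begin{proof}
The dilations $f\mapsto f(t\,\cdot)$ are contractions of $A(D)$, and they converge pointwise to the identity as $t\uparrow1$. Each of them factors as $A(D)\hookrightarrow A^2(D)\to A(D)$, where $A^2(D)$ is the Bergman space. The second arrow is compact, by Montel's theorem. A compact operator defined on a Hilbert space is a norm limit of finite rank operators, and the lemma follows.
\end{proof}

\subsection{A domain with a prescribed fiber}

We write the points of $\C^n$ as $(z,w)\in\C^{n-1}\times\C$.

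\begin{prop}\label{domain_prop}
Let $K$ be a nonempty polynomially convex compact subset of the closed unit ball of $\C^{n-1}$. There is a bounded, smoothly bounded, strictly star-shaped pseudoconvex domain $D\subset\C^n$ such that
\[
|w|\leq1\ \text{ on }\overline D,\qquad \overline D\cap\{w=1\}=K\times\{1\},\qquad A(D)|_{K\times\{1\}}=P(K).
\]
\end{prop}

\begin{proof}
Choose polynomials $p_k$ with $K=\bigcap_{k\geq1}\{|p_k|\leq1\}$, and a smooth convex function $\chi:\R\to[0,\infty)$ that vanishes exactly on $(-\infty,1]$. If the constants $c_k>0$ decrease fast enough, then $\varphi:=\sum_kc_k\chi(|p_k|^2)$ is smooth. It is nonnegative and plurisubharmonic, and its zero set is $K$. For a small $c>0$, put
\[
\rho(z,w):=|w|^2+\chi(|z|^2)+c\varphi(z),\qquad D:=\{\rho<1\}.
\]
The set $\{\rho\leq1\}$ lies in a compact set independent of $c$. By convexity, $t\chi'(t)\geq\chi(t)$ for $t\geq0$. Hence, on $\{\rho=1\}$,
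\[
\frac{d}{dt}\Big|_{t=1}\rho(tz,tw)=2|w|^2+2|z|^2\chi'(|z|^2)+O(c)\geq2-O(c).
\]
Fix $c$ so small that this is positive and $\rho(0)<1$. Then every ray from the origin meets $\{\rho=1\}$ exactly once, and transversally. So $D$ is a smoothly bounded and strictly star-shaped domain, with $\overline D=\{\rho\leq1\}$. It is pseudoconvex because $\rho$ is plurisubharmonic. The first two displayed properties are clear.

We are now in the Abstract Setting, with $Y=\overline D$, $A=A(D)$, $f_0=w$ and $Z=K\times\{1\}$. The space $A_Z$ is closed and contains the polynomials, so it contains $P(K)$. Conversely, if $f\in A(D)$ and $0<t<1$, then $z\mapsto f(tz,t)$ is holomorphic near $K$. It belongs to $P(K)$ by the Oka--Weil theorem. Letting $t\uparrow1$, we get $Rf\in P(K)$.
\end{proof}

\subsection{Application to the dimension conjecture}

\begin{proof}[Proof of Theorem \ref{intr_dim_thm}, given Theorem \ref{intr_poly_thm}]
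Let $K\subset\C^2$ be the set that Theorem \ref{intr_poly_thm} provides for $X=\U$. For $n\geq3$, we identify $K$ with $K\times\{0\}\subset\C^{n-1}$. This affects neither $P(K)$ nor polynomial convexity. Let $D_n$ be the domain of Proposition \ref{domain_prop}, and take $A=A(D_n)$ and $f_0=w$. Hypothesis i) of Theorem \ref{abstract_thm} holds by Lemma \ref{bap_lem}, and hypothesis ii) holds because $A_Z=P(K)$.
\end{proof}

If $D'$ is any strictly star-shaped bounded domain, Lemma \ref{bap_lem} also gives $\U\prec A(D_3)\prec A(D_3\times D')\prec\U$. So $A(D_3\times D')\simeq A(D_3)$, in contrast with the behavior of polydiscs.

\section{Two lemmas about the Cauchy--Riemann operator}\label{lemmas_sec}

Let $u$ be a smooth function on a complex vector space, and let $\alpha$ be a vector. We denote by $\partial_\alpha u(x)$ and $\db_\alpha u(x)$ the derivatives $\partial_t$ and $\partial_{\bar t}$ of $t\mapsto u(x+t\alpha)$ at $t=0$. Thus $\nabla_\alpha:=\partial_\alpha+\db_\alpha$ is the ordinary directional derivative. On Euclidean space, we put $|\db u|:=\sup_{|\alpha|\leq1}|\db_\alpha u|$. Area measure is denoted by $dA$.

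The first lemma is a form of Cauchy's estimate.

\begin{lem}\label{cauchy_lem}
Let $v$ be smooth near the disc $\{|t|\leq\rho\}$, and let $L$ be a Lipschitz constant for $\partial_{\bar t}v$ on this disc. Then
\[
|\partial_tv(0)|\leq\rho^{-1}\sup_{|t|\leq\rho}|v|+2\rho L.
\]
\end{lem}

\begin{proof}
The function $t^{-2}$ has integral zero on annuli centered at $0$. Hence, by Stokes' theorem,
\[
\int_{|t|=\rho}\frac{v\,dt}{t^2}-\int_{|t|=r}\frac{v\,dt}{t^2}=2i\int_{r<|t|<\rho}\frac{\partial_{\bar t}v(t)-\partial_{\bar t}v(0)}{t^2}\,dA .
\]
The right side has modulus at most $4\pi\rho L$. As $r\to0$, the second integral on the left tends to $2\pi i\,\partial_tv(0)$.
\end{proof}

The second lemma is the heart of the paper. It produces an entire function $g$ on $\C^2$ that behaves like a third independent variable: a suitable average of a holomorphic function near $z$, over points where $g$ is close to $y$, is almost holomorphic in $(z,y)$.

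\begin{lem}\label{grid_lem}
Let $\delta,\eta\in(0,1]$. There are an entire function $g$ on $\C^2$, a constant $M\geq1$, finitely many points $q_i\in\C^2$, and nonnegative functions $\chi_i\in C_c^\infty(\C^3)$ with the following properties. For $u\in C^\infty(\C^2)$ and $p=(z,y)\in\C^2\times\C$, put
\[
Tu(p):=\sum_iu(q_i)\chi_i(p),\qquad W(p):=\{q\in\C^2\colon\ |q-z|\leq\delta,\ |g(q)-y|\leq\delta\}.
\]
If $|p|\leq3$, and $\alpha,\alpha'\in\C^3$ have length at most $1$, then:
\begin{itemize}
\item[(a)] $\sum_i\chi_i(p)=1$, $\sum_i|\nabla_\alpha\chi_i(p)|\leq M$, and $q_i\in W(p)$ whenever $p\in\supp\chi_i$;
\item[(b)] $|\db_\alpha Tu(p)|+|\nabla_{\alpha'}\db_\alpha Tu(p)|\leq\eta\sup_{W(p)}|u|+M\sup_{W(p)}|\db u|$.
\end{itemize}
\end{lem}

\begin{proof}
Put $r:=\delta/6$, and let $h\in(0,r/10)$ be a mesh size, to be fixed at the end. The letter $C$ denotes constants that depend only on $\delta$.

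\emph{Step 1: a grid in $\C^3$.} Let $G:=h(\Z+i\Z)$ and $G'=G+h/2$. Consider three families of complex lines:
\begin{align*}
&\C\times\{b\}\times\{c\}&&(b,c\in G),\\
&\{a\}\times\C\times\{c\}&&(a,c\in G),\\
&\{a\}\times\{b\}\times\C&&(a\in G,\ b\in G').
\end{align*}
The first two families meet along $\Lambda:=G^3$, and the last two along $\Lambda':=G\times G'\times G$. The first and third are disjoint. So \emph{no point lies on three lines}. Let $\Gamma$ be the union of the finitely many lines of these families that meet the ball $\{|x|\leq4\}$. We call \emph{nodes} the points of $\Lambda\cup\Lambda'$ in this ball. On each line, $t$ denotes the free coordinate.

Fix a nonnegative $\chi_*\in C_c^\infty(\C^3)$ with integral $1$, supported in $\{|x|\leq r/2\}$. Let
\[
\chi(x):=h^{-6}\int_{[0,h)^6}\chi_*(x-x')\,dx'.
\]
Then $\chi$ is supported in $\{|x|<r\}$, its derivatives are bounded independently of $h$, and $h^6\sum_{\gamma\in\Lambda}\chi(\cdot-\gamma)=1$. For a function $v$ on the nodes, put
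\[
Sv(p):=h^6\sum_\gamma\chi(p-\gamma)v(\gamma),
\]
where $\gamma$ runs over the nodes in $\Lambda$. Define $S'v$ in the same way, using $\Lambda'$.

\emph{Step 2: summing along lines.} Fix $|p|\leq3$. Let $\mathcal D$ be the identity or one of the six real first order partial derivatives. We claim that, for $k=1,2,3$,
\begin{equation}\label{line_sum}
\mathcal D\,\partial_{\bar p_k}Sv(p)=h^4\sum_\ell\int_\ell v\,d\nu_\ell,
\end{equation}
where the sum has at most $Ch^{-4}$ terms, each $\ell$ is a line of $\Gamma$ at distance at most $r$ from $p$, and each $\nu_\ell$ has one of the two forms
\[
h^2\sum_{s\in G}\partial_{\bar s}\phi(s)\,\delta_s,\qquad\quad h^2\sum_{s\in G}\phi(s)\,\delta_s-h^2\sum_{s\in G'}\phi(s)\,\delta_s .
\]
Here $\delta_s$ is a point mass, $\|\phi\|_{C^2}\leq C$, and $\phi$ is supported in $\{|t-t_0|\leq r\}$, where $t_0$ is the point of $\ell$ nearest to $p$. All these measures are carried by nodes.

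For $k=1,2$, we group the terms of $Sv$ along the lines of the $k$-th family, and obtain measures of the first form. For $k=3$, we write $S=S'+(S-S')$. The terms of $S'$, grouped along the third family, give measures of the first form. The terms of $S-S'$, grouped along the second family, give measures of the second form. This proves the claim.

Let $\nu=\nu_\ell$ be one of these measures, and let $\widehat\nu(t):=\int(t-s)^{-1}d\nu(s)$. The total variation of $\nu$ is at most $C$, so $\int_{|t-t_0|\leq3r}|\widehat\nu|\,dA\leq C$. Moreover,
\begin{equation}\label{small_transform}
|\widehat\nu(t)|\leq Ch\qquad\text{if }|t-t_0|\geq2r.
\end{equation}
Indeed, for a measure of the first form, $\widehat\nu(t)$ is a Riemann sum for the integral $\int(t-s)^{-1}\partial_{\bar s}\phi(s)\,dA(s)$, which is zero. For one of the second form, it is the difference of two Riemann sums for the same integral. In both cases the integrand has Lipschitz constant at most $C$.

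Let $\vartheta:\ell\to[0,1]$ be a smooth cutoff, equal to $1$ for $|t-t_0|\leq2r$, supported in $\{|t-t_0|<3r\}$, and with $|\partial_{\bar t}\vartheta|\leq C$. Let $\psi:\ell\to[0,1]$ be any smooth function equal to $1$ at the nodes, and let $v$ be smooth near $\supp\psi$. By the Cauchy--Pompeiu formula,
\[
\int v\,d\nu=-\frac1\pi\int\widehat\nu\;\partial_{\bar t}(\vartheta\psi v)\,dA.
\]
Using \eqref{small_transform} on the support of $\partial_{\bar t}\vartheta$, we obtain
\begin{equation}\label{line_estimate}
\left|\int v\,d\nu\right|\leq C\left(h+\int|\widehat\nu|\,|\partial_{\bar t}\psi|\,dA\right)\sup|v|+C\sup|\partial_{\bar t}v|.
\end{equation}
Both suprema are taken over $\supp\psi\cap\{|t-t_0|\leq3r\}$. The points of this set are within distance $4r$ of $p$.

\emph{Step 3: moving the grid to $\C^2$.} Consider the linear map $\Pi(z,y):=z+y\omega$, where $\omega\in\C^2$ and $|\omega|\leq r/4$. We choose $\omega$ so that $\ker\Pi$ is not parallel to any of the following: a line of $\Gamma$; a plane containing two lines of $\Gamma$; a plane spanned by a line of $\Gamma$ and a node outside it. This excludes only finitely many proper affine subspaces of values of $\omega$. Then $\Pi$ maps the lines of $\Gamma$ bijectively onto distinct lines of $\C^2$. The set $\Sigma$ of points with more than one preimage in $\Gamma$ is finite, and it does not contain the image of any node.

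Choose a linear form $\lambda$ on $\C^2$ that is nonconstant on each image line, and such that the finite set $E:=\lambda(\Sigma)$ does not contain $\lambda\Pi(\gamma)$ for any node $\gamma$. Let $0\neq\omega'\in\ker\lambda$. For $\sigma>0$, the shear
\[
\Psi(q):=q+\sigma\sum_{a\in E}\frac{\omega'}{\lambda(q)-a}
\]
is an automorphism of $\C^2\setminus\lambda^{-1}(E)$, and $\lambda\Psi=\lambda$. Put $\Gamma^*:=\Gamma\setminus(\lambda\Pi)^{-1}(E)$. This is $\Gamma$ with finitely many punctures, none of which is a node.

The map $\Phi:=\Psi\Pi:\Gamma^*\to\C^2$ is injective. It is also proper, because it tends to infinity at the punctures and at the ends of the lines. So $\Phi(\Gamma^*)$ is a closed analytic curve in $\C^2$. Its only singularities are transversal crossings of two smooth branches, and these come from crossings of $\Gamma$. The function $y\circ\Phi^{-1}$ is continuous on this curve and holomorphic on each branch. Hence it extends holomorphically near every point: in coordinates in which two crossing branches are the axes, a function $f$ of this kind is extended by $f(z_1,0)+f(0,z_2)-f(0,0)$.

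By Cartan's extension theorem, a holomorphic function on a closed analytic subset of $\C^2$ is the restriction of an entire function \cite[Chapter VIII]{gunning_rossi}. So, for every $\sigma>0$, there is an entire $g$ with
\begin{equation}\label{g_identity}
g(\Phi(z,y))=y\qquad\forall(z,y)\in\Gamma^*.
\end{equation}

\emph{Step 4: conclusion.} On each line $\ell$ of $\Gamma$, choose a cutoff $\psi_\ell$ that vanishes within distance $\tau$ of the punctures, equals $1$ at distance at least $2\tau$ from them, and has gradient $O(1/\tau)$. The punctures do not depend on $\sigma$ and are not nodes. Hence, as $\tau\to0$ with $h$ fixed, $\int|\widehat\nu|\,|\partial_{\bar t}\psi_\ell|\,dA=O(\tau)$, uniformly for all the measures $\nu$ of Step 2 and all $p$. Fix $\tau$ so that these integrals are at most $h$ and $\psi_\ell=1$ at the nodes. Then fix $\sigma$ so small that $|\Phi-\Pi|\leq r$ on every $\supp\psi_\ell$.

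For each node $\gamma\in\Lambda$, put $q_\gamma:=\Phi(\gamma)$ and $\chi_\gamma:=h^6\chi(\cdot-\gamma)$. Then $Tu=S(u\circ\Phi)$. Suppose that $|p|\leq3$ and that $x\in\supp\psi_\ell$ satisfies $|x-p|\leq4r$. Then $|x|\leq4$, and by \eqref{g_identity}
\[
|\Phi(x)-z|\leq r+4|\omega|+4r\leq\delta,\qquad|g(\Phi(x))-y|\leq4r\leq\delta.
\]
So $\Phi(x)\in W(p)$. This proves (a), for $M$ large enough.

Finally, apply \eqref{line_sum} and \eqref{line_estimate} to $v=u\circ\Phi$. The map $\Phi$ is holomorphic on each punctured line, with bounded derivative on $\supp\psi_\ell$. Hence the left side of (b) is at most
\[
Ch\sup_{W(p)}|u|+M\sup_{W(p)}|\db u|
\]
for some $M$ independent of $p$ and $u$. Since $C$ depends only on $\delta$, we may choose $h$ at the outset so that $Ch\leq\eta$.
\end{proof}

\section{Polynomial algebras on compact subsets of $\C^2$}\label{proof_sec}

It remains to prove Theorem \ref{intr_poly_thm}. Replacing $X$ by $X\oplus_1\ell^1$, we may assume that $X$ is infinite-dimensional. By Markushevich's theorem \cite[Section 1.f]{lt}, there are unit vectors $e_j\in X$ with dense linear span, and functionals $e_j^*\in X^*$ with $e_i^*(e_j)=\delta_{ij}$. Put $\kappa_j:=\|e_j^*\|\geq1$.

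For $\xi\in\C^N$, let $\|\xi\|_*$ be the norm of the functional $e_j\mapsto\xi_j$ on the span of $e_1,\ldots,e_N$. Then
\begin{equation}\label{dual_norm}
\max_j|\xi_j|\leq\|\xi\|_*\leq\sum_j\kappa_j|\xi_j|.
\end{equation}

\subsection{The compact set}

Fix $0<\eps<1/4$, and let $B$ be the closed unit ball of $\C^2$. Put
\[
r_j:=\eps(1-2^{-j}),\qquad\rho_j:=\eps2^{-j-1},\qquad\theta_j:=\frac{\rho_j}{\kappa_1+\cdots+\kappa_j}.
\]
Notice that $r_j=r_{j-1}+2\rho_j$ and $\sum_{j\geq1}\theta_j\leq\eps$.

We define entire functions $g_j$ and constants $L_j$ inductively, starting from $L_0:=2$. Given $g_1,\ldots,g_{j-1}$ and $L_{j-1}$, choose $\delta_j\in(0,\theta_j]$ such that
\begin{equation}\label{delta_choice}
|g_i(q)-g_i(z)|\leq\theta_j\qquad\text{if }i<j,\quad q,z\in B,\quad|q-z|\leq\delta_j.
\end{equation}
Next, choose $\eta_j\in(0,1]$ such that
\begin{equation}\label{eta_choice}
2(1+\kappa_j)^2L_{j-1}\,\eta_j/\rho_j\leq\theta_j.
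\end{equation}
Lemma \ref{grid_lem}, applied to $\delta_j$ and $\eta_j$, gives $g_j$, $M_j$, $T_j$ and the sets $W_j(p)$. We put $L_j:=7(1+\kappa_j)^2M_jL_{j-1}$.

Write $G_j:=(g_1,\ldots,g_j)$, and define
\[
K_N:=\{z\in B\colon\ \|G_N(z)\|_*\leq1+\eps\},\qquad K:=\bigcap_{N\geq1}K_N.
\]
The compact sets $K_N$ decrease. The set $K$ is polynomially convex, since it is cut out of $B$ by the inequalities
\begin{equation}\label{J_bound}
\Big|\sum a_jg_j\Big|\leq(1+\eps)\Big\|\sum a_je_j\Big\|,
\end{equation}
where the sums are finite and the $g_j$ are entire.

\subsection{An estimate independent of the number of variables}

Fix $N\geq1$. For $0\leq j\leq N$, let $V_j:=\C^2\times\C^{N-j}$. We write its points as $(z,\zeta)$, where $\zeta=(\xi_{j+1},\ldots,\xi_N)$. We give it the norm $|z|+\|(0,\zeta)\|_*$, where $(0,\zeta)\in\C^N$ is $\zeta$ preceded by $j$ zeros. Let
\[
\Omega_j:=\{(z,\zeta)\in V_j\colon\ |z|\leq r_j,\ \|(G_j(z),\zeta)\|_*\leq1+r_j\}.
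\]
Thus $\Omega_0=\{0\}\times\{\|\xi\|_*\leq1\}$ and $\Omega_N\subseteq K_N$. For $u\in C^\infty(V_j)$, put
\[
|u|_j:=\sup_{\Omega_j}|u|,\qquad[u]_j:=\sup_{a,a'}\ \sup_{\Omega_j}\left(|\db_au|+|\nabla_{a'}\db_au|\right),
\]
where $a,a'$ range over the unit ball of $V_j$.

We let $T_j$ act on $z$, with $\zeta$ as a parameter, and we name the new variable $\xi_j$. This defines $T_j:C^\infty(V_j)\to C^\infty(V_{j-1})$. Finally, we define linear maps $S_j:C^\infty(V_j)\to X$ by
\[
S_0u:=\sum_{k=1}^N\frac{\partial u}{\partial\xi_k}(0,0)\,e_k,\qquad S_j:=S_{j-1}T_j.
\]

\begin{prop}\label{main_prop}
The sets $\Omega_j$ are nonempty. For $1\leq j\leq N$ and $u\in C^\infty(V_j)$,
\begin{equation}\label{step}
|T_ju|_{j-1}\leq|u|_j,\qquad L_{j-1}[T_ju]_{j-1}\leq\theta_j|u|_j+L_j[u]_j.
\end{equation}
For $0\leq j\leq N$ and $u\in C^\infty(V_j)$,
\begin{equation}\label{main}
\|S_ju\|\leq(1+\theta_1+\cdots+\theta_j)|u|_j+L_j[u]_j.
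\end{equation}
\end{prop}

\begin{proof}
Let $(z,y,\zeta)\in\Omega_{j-1}$ and $p:=(z,y)$. By \eqref{dual_norm}, $|y|\leq2$, so $|p|\leq3$ and Lemma \ref{grid_lem} applies at $p$. If $q\in W_j(p)$, then $|q|\leq r_j$. Also, by \eqref{dual_norm} and \eqref{delta_choice},
\[
\|(G_j(q),\zeta)-(G_{j-1}(z),y,\zeta)\|_*\leq(\kappa_1+\cdots+\kappa_j)\theta_j=\rho_j.
\]
Consequently,
\begin{equation}\label{room}
(q,\zeta+\zeta')\in\Omega_j\qquad\text{if }q\in W_j(p)\text{ and }\|(0,\zeta')\|_*\leq\rho_j.
\end{equation}
Together with part (a) of Lemma \ref{grid_lem}, this shows inductively that $\Omega_j\neq\emptyset$, and it gives the first inequality in \eqref{step}.

Let $\alpha,\alpha'$ be vectors of Euclidean length at most $1$ in the variables $(z,y)$. Let $\beta,\beta'$ be vectors in the variables $\zeta$, with $\|(0,\beta)\|_*\leq1$ and $\|(0,\beta')\|_*\leq1$. For $q\in W_j(p)$, apply Lemma \ref{cauchy_lem} to $t\mapsto u(q,\zeta+t\beta')$ on the disc $\{|t|\leq\rho_j\}$. By \eqref{room}, we get
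\begin{equation}\label{tail}
|\nabla_{\beta'}u(q,\zeta)|\leq\rho_j^{-1}|u|_j+3[u]_j.
\end{equation}
Put $v:=T_ju$. Derivatives in $\zeta$ commute with $T_j$. So, at the point $(z,y,\zeta)$,
\begin{align*}
|\db_\beta v|+|\nabla_{\beta'}\db_\beta v|&\leq[u]_j,\\
|\nabla_{\alpha'}\db_\beta v|&\leq M_j[u]_j,\\
|\db_\alpha v|+|\nabla_{\alpha'}\db_\alpha v|&\leq\eta_j|u|_j+M_j[u]_j,\\
|\nabla_{\beta'}\db_\alpha v|&\leq\eta_j\left(\rho_j^{-1}|u|_j+3[u]_j\right)+M_j[u]_j.
\end{align*}
The first two lines follow from part (a) of Lemma \ref{grid_lem}. The third is part (b), applied to $u(\cdot,\zeta)$. The fourth is part (b), applied to $\nabla_{\beta'}u(\cdot,\zeta)$, combined with \eqref{tail}.

By \eqref{dual_norm}, every vector in the unit ball of $V_{j-1}$ can be written as $\alpha+(1+\kappa_j)\beta$, with $\alpha$ and $\beta$ as above. Adding the four lines, we find
\[
[T_ju]_{j-1}\leq(1+\kappa_j)^2\left(2\eta_j\rho_j^{-1}|u|_j+7M_j[u]_j\right).
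\]
The second inequality in \eqref{step} now follows from \eqref{eta_choice} and the definition of $L_j$.

For $j=0$, duality and Lemma \ref{cauchy_lem} with $\rho=1$ give
\[
\|S_0u\|=\sup_{\|\beta\|_*\leq1}|\partial_\beta u(0,0)|\leq|u|_0+2[u]_0,
\]
which is \eqref{main}. The general case follows from \eqref{step} by induction on $j$.
\end{proof}

\subsection{Proof of Theorem \ref{intr_poly_thm}}

Since $\emptyset\neq\Omega_N\subseteq K_N$ for every $N$, the set $K$ is nonempty. By \eqref{J_bound}, the rule $Je_j:=g_j|_K$ defines an operator $J:X\to P(K)$ with $\|J\|\leq1+\eps$.

Let $f$ be an entire function on $\C^2$. Put $Q_0f:=0$ and $Q_Nf:=S_Nf$, where $S_N$ is the map constructed above with $N$ variables $\xi_1,\ldots,\xi_N$. Since $[f]_N=0$, estimate \eqref{main} gives
\begin{equation}\label{QN_bound}
\|Q_Nf\|\leq(1+\eps)\max_{K_N}|f|.
\end{equation}
If $F$ is an entire function on $V_{N-1}=\C^3$, then $[T_Nf-F]_{N-1}=[T_Nf]_{N-1}$. So \eqref{main} and \eqref{step} also give
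\begin{equation}\label{compare}
\|Q_Nf-S_{N-1}F\|\leq2|T_Nf-F|_{N-1}+\theta_N\max_{K_N}|f|.
\end{equation}
We apply \eqref{compare} in two ways.

First, take $F(z,\xi_N):=f(z)$. Then $T_1\cdots T_{N-1}F$ does not depend on $\xi_N$, so $S_{N-1}F=Q_{N-1}f$. By part (a) of Lemma \ref{grid_lem}, $|T_Nf-F|_{N-1}$ is at most the largest value of $|f(q)-f(z)|$ for $q,z\in B$ with $|q-z|\leq\delta_N$. Hence $\|Q_Nf-Q_{N-1}f\|=O(\theta_N)$, and the limit $Qf:=\lim_NQ_Nf$ exists in $X$. The sets $K_N$ decrease to $K$, so \eqref{QN_bound} yields $\|Qf\|\leq(1+\eps)\max_K|f|$. Thus $Q$ induces an operator
\[
Q:P(K)\longrightarrow X,\qquad\|Q\|\leq1+\eps.
\]
If $f=g_j$ and $j<N$, we can be more precise. We have $|g_j|\leq2$ on $K_N$, and so, by \eqref{delta_choice},
\begin{equation}\label{later}
\|Q_Ng_j-Q_{N-1}g_j\|\leq4\theta_N.
\end{equation}

Second, take $f=g_N$ and $F(z,\xi_N):=\xi_N$. By part (a) of Lemma \ref{grid_lem} and \eqref{room}, $T_1\cdots T_{N-1}F=\xi_N$ on $\Omega_0$. So $S_{N-1}F=e_N$. The definition of $W_N$ gives $|T_Ng_N-F|_{N-1}\leq\delta_N\leq\theta_N$. Therefore
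\begin{equation}\label{first}
\|Q_Ng_N-e_N\|\leq4\theta_N.
\end{equation}

Combining \eqref{later} and \eqref{first}, we obtain
\[
\|QJe_j-e_j\|\leq4\sum_{N\geq j}\theta_N\leq4\eps2^{-j}/\kappa_j.
\]
If $x$ is a finite linear combination of the $e_j$, its $j$-th coefficient has modulus at most $\kappa_j\|x\|$. Hence $\|QJ-I\|\leq4\eps<1$, and $QJ$ is invertible. After replacing $Q$ by $(QJ)^{-1}Q$, we have
\[
QJ=I,\qquad\|J\|\,\|Q\|\leq\frac{(1+\eps)^2}{1-4\eps}.
\]
As $\eps$ is arbitrarily small, this proves Theorem \ref{intr_poly_thm}, and with it Theorem \ref{intr_dim_thm}. \qed

\end{document}
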